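\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\W}{\mathbb W}
\newcommand{\Ll}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\Nn}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\newcommand{\eqd}{\overset{d}{=}}
\newcommand{\Rup}{\R^4_\uparrow}
\newcommand{\ngl}{O(\tau^\infty)}
\newcommand{\cut}{\mathsf c}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[An intrinsic characterization of the directed landscape]{Brownian invariance characterizes the directed landscape and the KPZ fixed point}
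\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an intrinsic characterization of the directed landscape, and hence of the KPZ fixed point. Consider a continuous random directed metric on the plane with stationary independent increments. Suppose that over a short time $t$ it is comparable to a parabola up to errors of order $t^\chi$, and decorrelates over distances $t^{2\chi}$, for some $\chi>1/4$. We prove that if its growth process preserves two-sided Brownian motion up to a height shift, then it is the directed landscape, up to a linear change of coordinates. No exact formula, scale invariance, shear invariance or reversibility is assumed. In particular, one eternal solution with independent spatial increments determines the law of the metric, and with it the structure of all other eternal solutions.
\end{abstract}

\maketitle
\tableofcontents

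\section{Introduction}

\subsection{Growth models and the KPZ universality class}
One-dimensional interfaces that grow by local random rules are expected to share a single scaling limit. This limit has two descriptions. The KPZ fixed point \cite{MQR} is a Markov process of height profiles, and the directed landscape \cite{DOV} is the random metric that drives it. Both were constructed from exactly solvable models, and convergence to them is known for a range of such models \cite{DV1,Wu,ACH}.

Both objects are also \emph{defined} by the outcome of an exact computation: Fredholm determinants in the first case, and last passage percolation in the Airy line ensemble in the second. These definitions do not explain why other models should have the same limit. For Brownian motion the explanation is a characterization by a few soft properties, which a scaling limit can be checked to have. The purpose of this paper is to prove such a characterization for the directed landscape.

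\subsection{Local landscapes}
Let $\Rup=\{(x,s;y,t)\in\R^4:s<t\}$. For a function $\M$ on $\Rup$, write $\M_t(x,y)=\M(x,0;y,t)$, and let $\M$ act on profiles by
\[
(f\diamond\M_t)(y)=\sup_{x\in\R}\,[f(x)+\M_t(x,y)].
\]
When $\M$ is the directed landscape $\Ll$, this is the KPZ fixed point started from $f$ \cite{NQR}.

\begin{definition}\label{def:local}
A random continuous function $\M:\Rup\to\R$ is a \textbf{local landscape} if the following hold for some $\chi>1/4$.
\begin{enumerate}[label=(L\arabic*),ref=(L\arabic*)]
\item\label{L1} (Composition) Almost surely, for all $x,y$ and $s<r<t$,
\[
\M(x,s;y,t)=\sup_z\,[\M(x,s;z,r)+\M(z,r;y,t)].
\]
\item\label{L2} (Stationary independent increments) The law of $\M$ is invariant under translations of the plane. For $s_1<\dots<s_n$, the functions $\M(\cdot,s_i;\cdot,s_{i+1})$ are independent.
\item\label{L3} (Short-time bound) There are a constant $C_0$ and random variables $\Theta_t\ge1$, with $\sup_{t\le1}\E\Theta_t^p<\infty$ for every $p$, such that for $0<t\le1$ and all $x,y$,
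\[
-C_0\frac{(x-y)^2}{t}-\Theta_tt^\chi(1+|y|)\le\M_t(x,y)\le-\frac{(x-y)^2}{C_0t}+\Theta_tt^\chi(1+|y|).
\]
\item\label{L4} (Spatial decorrelation) For every $p$ there is $C_p$ such that, for $0<t\le1$,
\[
|\Pp(A\cap A')-\Pp(A)\Pp(A')|\le C_pt^p
\]
whenever $A\in\sigma(\M_t(x,y):x,y\le0)$ and $A'\in\sigma(\M_t(x,y):x,y\ge t^{2\chi})$.
\end{enumerate}
\end{definition}

The directed landscape satisfies these conditions for every $\chi<1/3$.

\subsection{Invariant measures and eternal solutions}
Throughout, $B$ is a two-sided Brownian motion with diffusion coefficient $\sqrt2$ and $B(0)=0$, independent of all landscapes. We put $B_\theta(x)=B(x)+2\theta x$.

\begin{definition}
A local landscape $\M$ \textbf{preserves Brownian motion} if, for every $0<t\le1$, the process $B\diamond\M_t-(B\diamond\M_t)(0)$ has the law of $B$.
\end{definition}

The directed landscape preserves Brownian motion, and its stationary and long-time structure is now well understood. The processes $B_\theta$ are its only extremal invariant measures \cite{DS}. They are the time slices of the Busemann functions \cite{BSS}, which are \emph{eternal solutions}: functions $b$ with $b(\cdot,t)=b(\cdot,s)\diamond\Ll(\cdot,s;\cdot,t)$ for all $s<t$. Bhattacharjee, Busani and Sorensen \cite{BBS} proved that every eternal solution is, in a unique way, a max-plus convolution of Busemann functions with an upper semicontinuous weight; see also \cite{RS}. They interpret the Busemann process as the spectral data of the KPZ fixed point.

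We answer the inverse question of whether such data determine the dynamics. It turns out that the law of one Busemann function on one time slice is enough.

\begin{theorem}\label{thm:main}
Let $\M$ be a local landscape that preserves Brownian motion. Then there are constants $\lambda>0$ and $\mu,c\in\R$ such that, as random continuous functions on $\Rup$,
\begin{equation}\label{eq:main}
\M(x,s;y,t)\eqd\Ll(x+\mu s,\lambda s;\,y+\mu t,\lambda t)+c(t-s).
\end{equation}
Conversely, the right-hand side is always a local landscape that preserves Brownian motion.
\end{theorem}

\begin{remark}
The deterministic function $-(x-y)^2/(t-s)$ is a local landscape, so Brownian invariance cannot be dropped. If $W$ is an independent Brownian motion, then $\Ll(x,s;y,t)+W(t)-W(s)$ satisfies every hypothesis except \ref{L4}, so that condition cannot be dropped either.
\end{remark}

\begin{remark}
The KPZ equation also preserves Brownian motion, and at short times it moves heights by $t^{1/4}$ over distances $t^{1/2}$. It does not satisfy \ref{L1}, so it is not a counterexample at $\chi=1/4$. It does suggest that the condition $\chi>1/4$ expresses the absence of viscosity. We do not know whether the threshold is sharp.
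\end{remark}

\subsection{Consequences of Theorem \ref{thm:main}}

\medskip\noindent\textbf{The KPZ laws follow from the axioms.}
The hypotheses mention neither the exponents $1/3$ and $2/3$ nor any law other than the Gaussian. They force the $1{:}2{:}3$ scale invariance, the shear invariance, an exactly parabolic shape, and all the determinantal formulas of \cite{MQR}. For example, $\lambda^{-1/3}(\M(0,0;-\mu,1)-c)$ has the Tracy--Widom GUE distribution.

\medskip\noindent\textbf{One eternal solution determines the rest.}
The Gaussian law can be removed from the hypotheses as well.

\begin{corollary}\label{cor:eternal}
Let $\M$ be a local landscape with a continuous eternal solution $b$ such that $b(\cdot,0)$ is independent of the restriction of $\M$ to positive times. Suppose that the law of $b(\cdot,t)-b(0,t)$ does not depend on $t$, is not deterministic, and has stationary independent increments. Then, for some $\sigma,\lambda>0$ and $\theta,\mu,c\in\R$,
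\[
\M(x,s;y,t)\eqd\sigma\Ll(x+\mu s,\lambda s;y+\mu t,\lambda t)+\theta(y-x)+c(t-s).
\]
In particular, after this change of coordinates, the eternal solutions of $\M$ are exactly those classified in \cite{BBS}.
\end{corollary}

\begin{proof}
A continuous process with stationary independent increments that is not deterministic has the law of $\sigma B(x)+\theta x$ with $\sigma>0$. The function $\sigma^{-1}[\M(x,s;y,t)-\theta(y-x)]$ is then a local landscape that preserves Brownian motion, and Theorem \ref{thm:main} applies.
\end{proof}

\noindent\textbf{Identifying scaling limits.}
For a last passage or polymer model, \ref{L1} and \ref{L2} are expected of any limit, while \ref{L3} and \ref{L4} ask for a priori bounds with non-sharp exponents. Given tightness and these bounds, the theorem reduces the identification of a subsequential limit to showing that one stationary profile is asymptotically Brownian. We do not establish these inputs for any new lattice model here. Nor do we derive Brownian invariance from the other axioms.

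\subsection{Methods, contribution, and related work}
The closest earlier result is due to Dauvergne and Zhang \cite{DZ}. They proved that $\Ll$ is the only directed metric with independent increments whose marginals are those of the KPZ fixed point. Their theorem takes the law of the fixed point as an input. The work of the present paper is to derive that law from Brownian invariance, after which we apply their theorem. Dauvergne and Vir\'ag \cite{DV2} construct $\Ll$ on a half-plane from independent Brownian motions, by a limit of the RSK correspondence. Axiomatic uniqueness theorems in a similar spirit are known for the Liouville quantum gravity metric \cite{GM} and the critical stochastic heat flow \cite{Tsai}. To our knowledge, Theorem \ref{thm:main} is the first characterization of the KPZ fixed point that makes no reference to its exact formulas or to a solvable model.

The proof measures the set of Brownian paths lying between two barriers. The lower barrier is evolved forward by $\Ll$ and the upper barrier backward by $\M$. We show that the expected measure does not change when a time step $\tau$ is passed from one barrier to the other, up to an error $o(\tau)$. Telescoping arguments of this general type appear in \cite{QS} for exclusion processes and in \cite{DZ} for landscapes. Two new ingredients control the error.

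The first, in Section \ref{sec:short}, is a rigidity statement. Given a Brownian profile outside a window, the law of the evolved profile well inside the window depends on $\M$ only through three constants. These are the coefficients of a cubic cumulant generating function. The cubic is a short-time relative of the identities of Rains \cite{Rains} and Emrah, Janjigian and Sepp\"al\"ainen \cite{EJS}, and its leading term is the symbol of the Airy group used in \cite{MQR}. It follows that two dynamics with the same constants can be exchanged wherever the path is near the upper barrier but not the lower one.

The second, in Section \ref{sec:barriers}, is that the path is rarely near both barriers at the same place. Heuristically, contact with the upper barrier marks a geodesic, contact with the lower barrier marks a shock, and the two avoid each other. A correlation inequality bounds the measure of a double contact by about $\tau^{4\chi}$, which is $o(\tau)$. This bound needs no regularity of the upper barrier, which is essential because nothing is known about it.

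Section \ref{sec:prelim} collects preliminaries, and the proof is completed in Section \ref{sec:proof}. Exact solvability enters only through known properties of the reference object $\Ll$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}
Conditions \ref{L3} and \ref{L4} weaken as $\chi$ decreases, so we fix $\chi\in(1/4,1/3)$ and put $\kappa=(4\chi-1)/24$. The time step $\tau$ ranges over small numbers of the form $2^{-n}$. We use the scales
\[
\ell=\tau^{2\chi},\qquad g=\tau^{2\chi-4\kappa},\qquad r=\tau^{2\chi-8\kappa},\qquad\delta=\tau^{\chi-3\kappa},\qquad w=\tau^{\chi-5\kappa}.
\]
Thus $\sqrt\ell\ll\sqrt g\ll\delta\ll\sqrt r\ll w\ll1$, and each ratio is a power of $\tau$.

We write $\ngl$ for a quantity bounded by $C_p\tau^p$ for every $p$, and call an event \emph{negligible} if its probability is $\ngl$. Constants never depend on $\tau$, on spatial locations, or on test functions bounded by $1$. We use the following elementary fact. If a function is $\ngl$ on a fixed neighbourhood of $0$, and each of its derivatives is bounded there uniformly in $\tau$, then all its derivatives at $0$ are $\ngl$. To see this, take finite differences with step $\tau^p$.

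Let $\W$ be the $\sigma$-finite law of $h=\zeta+B$, where $\zeta$ is distributed according to Lebesgue measure. For every $z$, under $\W$ the value $h(z)$ is Lebesgue distributed and $h(z+\cdot)-h(z)$ is an independent copy of $B$.

\subsection{The directed landscape}
We use the following known results.

\begin{proposition}\label{prop:known}
\leavevmode
\begin{enumerate}[label=(\roman*),ref=(\roman*),font=\normalfont]
\item\label{k:sym} \cite{DOV,DV1} $\Ll$ satisfies \ref{L1} and \ref{L2}. As processes in $(x,y)$,
\[
\Ll_t(x,y)\eqd\Ll_t(y,x)\eqd t^{1/3}\Ll_1(t^{-2/3}x,t^{-2/3}y).
\]
The process $y\mapsto\Ll_1(0,y)+y^2$ is stationary.
\item\label{k:shape} \cite[Corollary 10.7]{DOV} There is a random variable $K$ with all moments finite such that, for all $v=(x,s;y,t)\in\Rup$,
\[
\Bigl|\Ll(v)+\frac{(x-y)^2}{t-s}\Bigr|\le K(t-s)^{1/3}\log^{4/3}\Bigl(\frac{2(\|v\|+2)}{t-s}\Bigr)\log^{2/3}(\|v\|+2).
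\]
\item\label{k:BM} \cite{MQR,NQR} For all $t>0$, $B\diamond\Ll_t-(B\diamond\Ll_t)(0)\eqd B$.
\item\label{k:density} \cite{Dau} On any fixed compact interval, the increments of $y\mapsto\Ll_1(0,y)$ have a bounded density with respect to the increments of $B$.
\item\label{k:DZ} \cite[Theorem 1.1]{DZ} Let $\M$ be a random continuous function on $\Rup$ with independent increments that satisfies the reverse triangle inequality. If $\M(x,s;\cdot,\cdot)\eqd\Ll(x,s;\cdot,\cdot)$ for each fixed $(x,s)$, then $\M\eqd\Ll$.
\end{enumerate}
\end{proposition}

For $\lambda>0$, let $\Nn=\Nn^{\lambda,\mu,c}$ denote the right-hand side of \eqref{eq:main}. For $\lambda=0$, let $\Nn$ denote the deterministic evolution $f\diamond\Nn_t=f(\cdot+\mu t)+ct$. The next two lemmas are proved in Appendix \ref{app}.

\begin{lemma}\label{lem:N}
For $\lambda>0$, $\Nn$ is a local landscape for every $\chi\in(1/4,1/3)$, it preserves Brownian motion, and
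\[
\E(B_\theta\diamond\Nn_t)(0)=t(c+2\mu\theta+\lambda\theta^2).
\]
\end{lemma}

\begin{lemma}\label{lem:reverse}
Let $\lambda\ge0$, let $\gamma$ be a continuous function that is bounded above, and let $G\ge0$ be measurable. Then
\[
\int\one\{h\ge\gamma\}\,\E G(h\diamond\Nn_t)\,\W(dh)=\int\Pp(h\ge\gamma\diamond\Nn_t)\,G(h)\,\W(dh).
\]
\end{lemma}

\subsection{Localization}
For a local landscape $\M$, define the truncated step
\[
Th(y)=T^\M h(y)=\max_{|x-y|\le\ell}\,[h(x)+\M_\tau(x,y)].
\]
When $\lambda=0$ we set $T^\Nn h=h\diamond\Nn_\tau$.

\begin{lemma}\label{lem:loc}
Fix $\theta$ and let $h=B_\theta$. Outside a negligible event, $Th(y)=(h\diamond\M_\tau)(y)$ and $|Th(y)-h(y)|\le\delta/2$ for all $|y|\le\tau^{-2}$. Moreover, for every $p$,
\[
\|Th(0)\|_p\le C_p\tau^\chi\quad\text{and}\quad\E\,Th(0)=\E(h\diamond\M_\tau)(0)+\ngl.
\]
\end{lemma}

\begin{proof}
By translation invariance and a union bound, we may assume $|y|\le1$. Fix a small $\epsilon>0$. There is a random variable $\Theta'$ with all moments finite such that
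\[
|h(x)-h(y)|\le\Theta'\bigl(|x-y|^{1/2-\epsilon}+|x-y|\bigr)\quad\text{for }|y|\le1,\ x\in\R.
\]
Outside a negligible event, $\Theta_\tau$ and $\Theta'$ are at most $\tau^{-\epsilon}$. By \ref{L3}, a point $x$ at distance $D$ from $y$ then does worse than $x=y$ as soon as
\[
\frac{D^2}{C_0\tau}>\tau^{-\epsilon}\bigl(D^{1/2-\epsilon}+D+4\tau^\chi\bigr).
\]
This holds for all $D\ge\ell$, because $\chi<1/3$. Condition \ref{L3} also gives
\[
|Th(y)-h(y)|\le\max_{|x-y|\le\ell}|h(x)-h(y)|+2\Theta_\tau\tau^\chi,
\]
which proves the two bounds on $Th$. The last claim follows from the Cauchy--Schwarz inequality, since $(h\diamond\M_\tau)(0)$ has bounded moments by \ref{L3}.
\end{proof}

\section{Evolution of Brownian motion over a short time}\label{sec:short}

In this section, $\M$ is any local landscape that preserves Brownian motion. For $0\le d\le1$, define
\[
\xi=TB(0)-B(-3\ell),\qquad Z=\bigl(TB(y)-TB(0)\bigr)_{0\le y\le d},\qquad\xi'=B(d+3\ell)-TB(d).
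\]
The laws of $\xi$ and $\xi'$ do not depend on $d$. By Lemma \ref{lem:loc}, their $L^p$ norms are at most $C_p\tau^\chi$. We call a frequency $k$ \emph{low} if $|k|\le\tau^{-\chi+\kappa}$.

\subsection{Approximate independence}

\begin{lemma}\label{lem:factor}
For low $k,k'$ and measurable $\varphi$ with $|\varphi|\le1$,
\[
\E\bigl[e^{ik\xi}\varphi(Z)e^{ik'\xi'}\bigr]=\E e^{ik\xi}\cdot\E\varphi(B|_{[0,d]})\cdot\E e^{ik'\xi'}+\ngl.
\]
\end{lemma}

\begin{proof}
Put $\eta=B(-3\ell)-TB(-6\ell)$ and $\eta'=TB(d+6\ell)-B(d+3\ell)$. The three objects $\eta$, $(\xi,Z,\xi')$ and $\eta'$ depend on increments of $B$ over intervals with disjoint interiors. They depend on $\M_\tau(x,y)$ only for $x,y$ in $(-\infty,-5\ell]$, $[-\ell,d+\ell]$ and $[d+5\ell,\infty)$, respectively. Apply \ref{L4} twice conditionally on $B$, and then use the independence of the Brownian increments. This gives
\[
\E\bigl[e^{ik(\eta+\xi)}\varphi(Z)e^{ik'(\xi'+\eta')}\bigr]=\E e^{ik\eta}\cdot\E\bigl[e^{ik\xi}\varphi(Z)e^{ik'\xi'}\bigr]\cdot\E e^{ik'\eta'}+\ngl.
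\]
On the other hand, $\eta+\xi$, $Z$ and $\xi'+\eta'$ are the increments of $TB$ over three consecutive intervals. By Lemma \ref{lem:loc} and Brownian invariance, the left-hand side equals
\[
e^{-6\ell k^2}\cdot\E\varphi(B|_{[0,d]})\cdot e^{-6\ell k'^2}+\ngl.
\]
For low frequencies, $\E e^{ik\eta}$ and $\E e^{ik'\eta'}$ are $1+O(\tau^\kappa)$, so we may divide by them. This yields a product formula of the stated form. Its first and last factors are identified by taking $\varphi=1$ and setting $k'=0$ or $k=0$.
\end{proof}

\subsection{The cubic law}

\begin{lemma}\label{lem:cubic}
There are constants $c,\mu\in\R$ and $\lambda\ge0$ such that, with $\Lambda(\alpha)=c\alpha+\mu\alpha^2+\lambda\alpha^3/3$, for all low $k$,
\begin{equation}\label{eq:cubic}
\E e^{ik\xi}=e^{-3\ell k^2+\tau\Lambda(ik)}+\ngl,\qquad\E e^{ik\xi'}=e^{-3\ell k^2-\tau\Lambda(ik)}+\ngl.
\end{equation}
These constants are determined by
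\begin{equation}\label{eq:velocity}
\lim_{\tau\to0}\tau^{-1}\E(B_\theta\diamond\M_\tau)(0)=c+2\mu\theta+\lambda\theta^2,\qquad\theta\in\R.
\end{equation}
\end{lemma}

\begin{proof}
Let $q_j(\tau)$ be the $j$th cumulant of $\xi$, with $6\ell$ subtracted when $j=2$.

\smallskip\noindent\textbf{Step 1: the cumulants are additive in time.}
Let $h_t=B\diamond\M_t$, and consider
\[
X=h_{2\tau}(3\ell)-B(-3\ell)=[h_\tau(0)-B(-3\ell)]+[h_{2\tau}(3\ell)-h_\tau(0)].
\]
The profile $h_\tau-h_\tau(0)$ is Brownian and independent of $\M(\cdot,\tau;\cdot,2\tau)$. Take $d=4\ell$. By \ref{L1} and Lemma \ref{lem:loc}, outside a negligible event the first bracket is $\xi$ and the second is
\[
\max_{|x-3\ell|\le\ell}\,[Z(x)+\M(x,\tau;3\ell,2\tau)].
\]
If $Z$ is replaced by $B$, this maximum has the law of $\xi$. Integrating out $\M(\cdot,\tau;\cdot,2\tau)$ and applying Lemma \ref{lem:factor} with $k'=0$, we get $\E e^{ikX}=(\E e^{ik\xi})^2+\ngl$ for $|k|\le1$.

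Now let $\tilde\xi$ and $\tilde\ell\le2\ell$ be the versions of $\xi$ and $\ell$ for the step $2\tau$. Outside a negligible event, $X$ is also the sum of a copy of $\tilde\xi$ and an independent centered Gaussian of variance $12\ell-6\tilde\ell$. Comparing derivatives at $k=0$ gives $q_j(2\tau)=2q_j(\tau)+\ngl$. Summing over dyadic scales, we find constants $c_j$ with
\[
q_j(\tau)=c_j\tau+\ngl.
\]

\smallskip\noindent\textbf{Step 2: only three cumulants survive.}
We have $|q_j(\tau)|\le C_j\tau^{j\chi}$ and $4\chi>1$, so $c_j=0$ for $j\ge4$. Set $c=c_1$, $\mu=c_2/2$ and $\lambda=c_3/2$. For low $k$ we have $\E e^{ik\xi}=1+O(\tau^\kappa)$, so the $j$th derivative of $\log\E e^{ik\xi}$ is $O(\tau^{j\chi})$. The Taylor remainder of order $j$ is therefore $O(\tau^{j\kappa})$. Since $j$ is arbitrary, the first formula in \eqref{eq:cubic} follows.

For the second, take $d=0$. Then $S=\xi+\xi'=B(3\ell)-B(-3\ell)$, and Lemma \ref{lem:factor} gives $\E e^{ik\xi}\,\E e^{ik\xi'}=e^{-6\ell k^2}+\ngl$.

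\smallskip\noindent\textbf{Step 3: identification of the constants.}
Keep $d=0$. By the Cameron--Martin formula,
\[
V(\theta):=\E\bigl[\xi e^{\theta S-6\ell\theta^2}\bigr]=\E\,TB_\theta(0)+6\ell\theta.
\]
The derivative $V^{(j)}(0)$ is the joint cumulant of $\xi$ and $j$ copies of $S$. By Lemma \ref{lem:factor}, the mixed cumulants of $(\xi,\xi')$ are $\ngl$. Hence $V^{(j)}(0)$ equals the $(j+1)$th cumulant of $\xi$, up to $\ngl$. For bounded $\theta$, the Cauchy--Schwarz inequality gives $|V'''(\theta)|\le C\|\xi\|_2\,\ell^{3/2}=O(\tau^{4\chi})=o(\tau)$. Taylor's formula and Lemma \ref{lem:loc} now give \eqref{eq:velocity}.

Finally, $(B_\theta\diamond\M_\tau)(0)$ is a supremum of affine functions of $\theta$. The limit in \eqref{eq:velocity} is therefore convex, so $\lambda\ge0$.
\end{proof}

From now on, $\lambda,\mu,c$ are the constants of $\M$, and $\Nn=\Nn^{\lambda,\mu,c}$ is independent of $\M$. The conclusions of Lemmas \ref{lem:loc}--\ref{lem:cubic} hold for $\Nn$ with the \emph{same} polynomial $\Lambda$. For $\lambda>0$ this follows from Lemma \ref{lem:N} and \eqref{eq:velocity}. For $\lambda=0$ it is immediate, as $\xi$, $Z$ and $\xi'$ are then independent and Gaussian.

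\subsection{Exchanging the dynamics inside a window}

\begin{proposition}\label{prop:exchange}
Let $2g\le b-a\le1$ and $h=B-B(a)$. The total variation distance between the laws of
\[
\bigl(h(b),\,T^\M h|_{[a+g,b-g]}\bigr)\quad\text{and}\quad\bigl(h(b),\,T^\Nn h|_{[a+g,b-g]}\bigr)
\]
is $\ngl$.
\end{proposition}

\begin{proof}
Translate so that $[a+g,b-g]=[0,d]$. For either dynamics, the pair is the same function of $(X,Z,X')$, where $X=TB(0)-B(a)$ and $X'=B(b)-TB(d)$. The differences $X-\xi$ and $X'-\xi'$ are independent centered Gaussians of variance $2(g-3\ell)$, independent of $(\xi,Z,\xi')$. Let $\rho$ be their density. For any bounded $\Phi$,
\[
\E\,\Phi(X,Z,X')=\iint\E\bigl[\rho(x-\xi)\,\Phi(x,Z,x')\,\rho(x'-\xi')\bigr]\,dx\,dx'.
\]
Suppose $|\Phi|\le1$, fix $(x,x')$, and put $\varphi=\Phi(x,\cdot,x')$. By Fourier inversion the integrand equals
\[
\frac1{(2\pi)^2}\iint e^{-ikx-ik'x'}e^{-(g-3\ell)(k^2+k'^2)}\,\E\bigl[e^{ik\xi}\varphi(Z)e^{ik'\xi'}\bigr]\,dk\,dk'.
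\]
If $k$ is not low, then $gk^2\ge\tau^{-2\kappa}$. So the region where $k$ or $k'$ is not low contributes $\ngl$. On the remaining region, Lemmas \ref{lem:factor} and \ref{lem:cubic} show that the expectation is the same for $\M$ and $\Nn$, up to $\ngl$. Integrate over $|x|,|x'|\le1$. The event that $|X|>1$ or $|X'|>1$ is negligible.
\end{proof}

\section{Brownian motion between two barriers}\label{sec:barriers}

Fix two nonempty finite lists of points $(x_i,u_i)$ and $(y_j,v_j)$ in $\R^2$, and fix $s_0\in(0,1]$. Constants in this section may depend on these data. Let $\Ll'$ and $\M'$ be copies of $\Ll$ and $\M$, and let $U$ be uniform on $[0,s_0]$. These three are independent of each other and of $\M$ and $\Nn$. For $s\in[0,1]$ and $t\in(0,1]$, define the \textbf{lower} and \textbf{upper barriers}
\begin{align*}
\gamma_s&=\max_i\gamma^i_s,\qquad\gamma_s^i(y)=U+u_i+cs+\Ll'(x_i,0;y+\mu s,s_0+\lambda s),\\
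\Gamma_t(x)&=\min_j\,[v_j-\M'_t(x,y_j)].
\end{align*}
Let $\Gamma_0(x)=\min\{v_j:y_j=x\}$, with $\min\varnothing=+\infty$. The main result of this section is the following.

\begin{proposition}\label{prop:step}
Uniformly in $s,t\in[0,1]$,
\begin{equation}\label{eq:step}
\Bigl|\,\E\int\one\{h\ge\gamma_s\}\Bigl(\one\{h\diamond\M_\tau\le\Gamma_t\}-\one\{h\diamond\Nn_\tau\le\Gamma_t\}\Bigr)\W(dh)\Bigr|\le C\tau^{1+\kappa}.
\end{equation}
\end{proposition}

Put $R=1/\tau$ and $N=\lceil9/\kappa\rceil$. Let $z_0<\dots<z_J$ be the points of $r\Z$ in $[-R-2r,R+2r]$, so that $J\le C\tau^{-2}$. A \textbf{window} is an interval $[z_m,z_n]$ with $0<n-m\le N$. Define
\[
H_0(h)=\one\{|h(z_0)|\le R^2\}.
\]
The measure $H_0\W$ has total mass $2R^2$. Under this measure, we may therefore discard polynomially many negligible events that depend only on the increments of $h$ and on the landscapes, at a cost of $\ngl$.

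\subsection{Contact with both barriers is rare}
Let $\Gamma:\R\to(-\infty,\infty]$ be a deterministic lower semicontinuous function that is $+\infty$ outside $[-R,R]$. For a window $[a,b]$, let $\mathsf P_{ab}$ be the event that $H_0(h)=1$ and both of the following hold:
\begin{enumerate}[label=(\alph*),ref=(\alph*)]
\item\label{p:up} $h\le\Gamma+\delta$ everywhere, and $h(y)>\Gamma(y)-\delta$ for some $y\in[a,b]$;
\item\label{p:low} $h\ge\gamma_s$ outside $(a,b)$, and $h(x)<\gamma_s(x)$ for some $x\in(a,b)$.
\end{enumerate}

\begin{lemma}\label{lem:pinch}
Uniformly in $\Gamma$ and $s$, we have $\sum_{[a,b]}(\W\otimes\Pp)(\mathsf P_{ab})\le C\tau^{1+\kappa}$, where the sum is over all windows.
\end{lemma}

\begin{proof}
We may assume that $\Gamma_{ab}:=\inf_{[a,b]}\Gamma$ is finite, since otherwise \ref{p:up} fails. For $z\in\{a,b\}$, let
\[
\mathsf E_{ab}^z=\{h\le\Gamma+\delta\text{ everywhere},\ |h(z)-\Gamma_{ab}|\le2w\}.
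\]
We discard the negligible event that $h$ oscillates by more than $w$ on $[a,b]$. Then \ref{p:up} implies $\mathsf E^z_{ab}$ for both choices of $z$.

\smallskip\noindent\textbf{Step 1: the lower barrier costs a factor $w^3$.}
If \ref{p:low} holds for $\gamma_s$, then it holds for one of the $\gamma_s^i$. Fix such an $i$, and put $\beta=-2(a+\mu s-x_i)/(s_0+\lambda s)$. By Proposition \ref{prop:known}\ref{k:sym} and \ref{k:density}, the increments of $\gamma_s^i(x)-\beta x$ on $[a-2,a+2]$ have a density with respect to those of $B$ that is bounded uniformly in $a$ and $s$. In particular, we may discard the event that this function oscillates by more than $w$ on $[a,b]$.

Let $z=b$ if $\beta\ge0$ and $z=a$ otherwise, and put $f=\gamma_s^i-h$. Then $f\le f(z)+2w$ on $[a,b]$. By \ref{p:low}, $f$ is positive somewhere in $(a,b)$ and nonpositive outside $(a,b)$. Hence
\begin{equation}\label{eq:two}
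f(z)\in[-2w,0]\qquad\text{and}\qquad f(x)-f(z)\le2w\ \text{ for all }|x-z|\le1.
\end{equation}
Given everything except $U$, the first event in \eqref{eq:two} has probability at most $2w/s_0$. The second does not involve $U$. Let $\Psi(h)$ be its probability given $h$. This is a nondecreasing function of $h-h(z)$. The density bound and Lemma \ref{lem:gauss}\ref{g:persist} give
\[
\E\Psi(B)\le C\,\Pp\bigl(\sqrt2B(x)+\beta x\le2w\text{ for all }|x|\le1\bigr)\le Cw^2.
\]
Given $h(z)$, the indicator of $\mathsf E^z_{ab}$ is a \emph{nonincreasing} function of $h-h(z)$. By Lemma \ref{lem:gauss}\ref{g:harris}, it is negatively correlated with $\Psi$. Summing over $i$, we obtain
\begin{equation}\label{eq:pinch1}
(\W\otimes\Pp)(\mathsf P_{ab})\le Cw^3\sum_{z\in\{a,b\}}\W(\mathsf E^z_{ab})+\ngl.
\end{equation}

\smallskip\noindent\textbf{Step 2: summing over contacts with the upper barrier.}
Let $\psi(y)=10w(1-|y-z|/w^2)^+$. Then $\int\psi'^2=200$, and $\psi\ge9w$ on $[a,b]$. If $h\in\mathsf E^z_{ab}$ oscillates by at most $w$ on $[a,b]$, then $\sup_{[a,b]}(h-\Gamma)\ge-3w$. So $h+\psi$ belongs to
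\[
\mathsf F_z=\bigl\{h:\ \sup(h-\Gamma)\in[6w,11w],\ \ h-\Gamma\le w\text{ outside }[z-w^2,z+w^2]\bigr\}.
\]
The logarithm of the Cameron--Martin density for the shift by $\psi$ is a Gaussian function of the increments of $h$, with bounded mean and variance. So the density lies in $[\tau^\kappa,\tau^{-\kappa}]$ outside a negligible event. On $\mathsf E_{ab}^z$, the value $h(z)$ is confined to an interval of length $4w$. It follows that
\[
\W(\mathsf E^z_{ab})\le\tau^{-\kappa}\,\W(\mathsf F_z)+\ngl.
\]
The sets $\mathsf F_z$ and $\mathsf F_{z'}$ are disjoint if $|z-z'|>2w^2$. All of them lie in $\{\sup(h-\Gamma)\in[6w,11w]\}$, whose $\W$-measure is at most $5w$. Hence $\sum_n\W(\mathsf F_{z_n})\le Cw\cdot w^2/r=Cw\tau^{-2\kappa}$.

Each grid point is an endpoint of at most $2N$ windows. By \eqref{eq:pinch1}, the sum in the lemma is at most $Cw^4\tau^{-3\kappa}=C\tau^{4\chi-23\kappa}=C\tau^{1+\kappa}$.
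\end{proof}

\subsection{Proof of Proposition \ref{prop:step}}
\mbox{}

\smallskip\noindent\textbf{Step 1: truncation.}
Write $h=\zeta+B$. The event $\{h\ge\gamma_s,\ h\diamond\M_\tau\le\Gamma_t\}$ is the event $\zeta\in[\zeta_-,\zeta_+]$, where
\begin{equation}\label{eq:zeta}
\zeta_-=\sup(\gamma_s-B),\qquad\zeta_+=\inf(\Gamma_t-B\diamond\M_\tau).
\end{equation}
By \ref{L3} and Proposition \ref{prop:known}\ref{k:shape}, the functions $-\gamma_s$ and $\Gamma_t$ grow at least quadratically, while $B$ and $B\diamond\M_\tau$ grow at most linearly. The random constants in these bounds, and the values $\gamma_s(0)$ and $\Gamma_t(y_1)$, have moments bounded uniformly in $s,t,\tau$. So $\zeta_\pm$ have bounded moments, and outside a negligible event the infimum defining $\zeta_+$ is attained in $[-R,R]$. The same holds for $\Nn$.

At a cost of $\ngl$, we may therefore insert the factor $H_0$ in \eqref{eq:step} and replace $\Gamma_t$ by the function $\Gamma$ that equals $\Gamma_t$ on $[-R,R]$ and $+\infty$ elsewhere. By Lemma \ref{lem:loc}, we may also replace the two evolutions by $T^\M$ and $T^\Nn$. We condition on $\Gamma$ from now on.

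For $0\le n\le J$, define the hybrid indicator
\[
Y_n=\one\{T^\M h\le\Gamma\text{ on }(-\infty,z_n]\}\cdot\one\{T^\Nn h\le\Gamma\text{ on }(z_n,\infty)\},
\]
and put $H=H_0\one\{h\ge\gamma_s\}$. We must bound $\E\int H\,(Y_J-Y_0)\,d\W$.

Let $\mathsf R$ be the event that the following hold on $[-2R,2R]$: the function $h$ oscillates by at most $\delta/2$ on each interval of length $g$, and $|T^\M h-h|$ and $|T^\Nn h-h|$ are at most $\delta/2$. Its complement is negligible. On $\mathsf R$,
\begin{equation}\label{eq:below}
\text{if some $Y_n$ equals $1$, then $h\le\Gamma+\delta/2$ everywhere.}
\end{equation}

\smallskip\noindent\textbf{Step 2: cut points.}
Put $\underline\Gamma_n=\inf_{|y-z_n|\le g}\Gamma(y)$ and $\cut_n=\one\{h(z_n)<\underline\Gamma_n-\delta\}$. We call $n$ a \emph{cut point} if $\cut_n=1$. Both $0$ and $J$ are cut points. On $\mathsf R$,
\begin{equation}\label{eq:cut}
\cut_n=1\quad\Longrightarrow\quad T^\M h\le\Gamma\ \text{ and }\ T^\Nn h\le\Gamma\ \text{ on }[z_n-g,z_n+g].
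\end{equation}
Telescoping along consecutive cut points gives
\begin{equation}\label{eq:tele}
Y_J-Y_0=\sum_{m<n}\cut_m\cut_n\prod_{m<k<n}(1-\cut_k)\,(Y_n-Y_m).
\end{equation}
Suppose that $\mathsf R$ holds and some $Y_n$ equals $1$. By \eqref{eq:below}, every index $k$ that is not a cut point satisfies $|h(z_k)-\underline\Gamma_k|\le\delta$. Given $h$ up to $z_{k-1}$, this has probability at most $C\delta/\sqrt r=C\tau^\kappa$. The terms of \eqref{eq:tele} with $n-m>N$ therefore contribute at most $CR^2J^2\tau^{\kappa N}+\ngl=O(\tau^3)$, and we drop them.

In each remaining term, expand the product over $k$. It becomes a signed sum of the quantities $\cut_I(Y_n-Y_m)$, where $\{m,n\}\subseteq I\subseteq\{m,\dots,n\}$ and $\cut_I=\prod_{k\in I}\cut_k$. Split $Y_n-Y_m$ into differences along consecutive elements of $I$. After renaming indices, we are left with a signed sum of terms
\[
D=\E\int H\,\cut_I\,(Y_n-Y_m)\,d\W,
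\]
in which $[z_m,z_n]$ is a window and $I$ contains $m$ and $n$ \emph{but no index between them}. The number of terms associated with each window is bounded in terms of $N$.

\smallskip\noindent\textbf{Step 3: a single window.}
Fix such a term and write $[a,b]=[z_m,z_n]$. Let $D'$ be obtained from $D$ by replacing $H$ with
\[
H'=H_0\one\{h\ge\gamma_s\text{ outside }(a,b)\}.
\]
If $H\ne H'$, then condition \ref{p:low} holds. If $\mathsf R$ holds and $Y_n\ne Y_m$, then condition \ref{p:up} holds. Indeed, one of $Y_m,Y_n$ equals $1$, so \eqref{eq:below} applies, and one of the two evolved profiles exceeds $\Gamma$ somewhere in $[a,b]$. Hence
\begin{equation}\label{eq:DD}
|D-D'|\le(\W\otimes\Pp)(\mathsf P_{ab})+\ngl.
\end{equation}

We claim that $D'=\ngl$. By \eqref{eq:cut}, on $\mathsf R\cap\{\cut_I=1\}$ we have
\[
Y_n-Y_m=A_-A_+\bigl(\varphi(T^\M h)-\varphi(T^\Nn h)\bigr),
\]
where $\varphi(f)=\one\{f\le\Gamma\text{ on }[a+g,b-g]\}$ and
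\[
A_-=\one\{T^\M h\le\Gamma\text{ on }(-\infty,a-g]\},\qquad A_+=\one\{T^\Nn h\le\Gamma\text{ on }[b+g,\infty)\}.
\]
Since $g\gg\ell$, condition \ref{L4} and the independence of $\M$ and $\Nn$ allow us to factor the expectation over the landscapes, for fixed $h$. Thus
\[
D'=\int\Phi(h)\,\E\bigl[\varphi(T^\M h)-\varphi(T^\Nn h)\bigr]\,\W(dh)+\ngl,\qquad\Phi=\cut_I\cdot\E H'\cdot\E A_-\cdot\E A_+.
\]
Here $0\le\Phi\le H_0$, and $\Phi$ depends only on $h$ outside $(a,b)$. The other factor depends only on $h$ on $[a,b]$. By the Markov property, we may replace $\Phi$ by its conditional expectation given $(h(a),h(b))$. For each fixed value of $h(a)$, the resulting integral is $\ngl$ by Proposition \ref{prop:exchange}. Values with $|h(a)|>2R^2$ contribute $\ngl$ in total, because of the factor $H_0$. Integrating over the remaining values proves the claim.

Summing \eqref{eq:DD} over all terms and applying Lemma \ref{lem:pinch} completes the proof. \qed

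\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

The converse statement is Lemma \ref{lem:N}. Let $\M$ be a local landscape that preserves Brownian motion, and let $\Nn$ be the evolution associated with it after Lemma \ref{lem:cubic}. Fix a dyadic rational $t\in(0,1]$.

\smallskip\noindent\textbf{Step 1: moving time from one barrier to the other.}
For $s\in[0,t]$, put
\[
A(s)=\E\,\W(\gamma_s\le h\le\Gamma_{t-s}).
\]
Suppose $s+\tau\le t$. By \ref{L1} and \ref{L2},
\[
A(s)=\E\,\W(h\ge\gamma_s,\ h\diamond\M_\tau\le\Gamma_{t-s-\tau}).
\]
Since $\gamma_s\diamond\Nn_\tau\eqd\gamma_{s+\tau}$, Lemma \ref{lem:reverse} gives
\[
A(s+\tau)=\E\,\W(h\ge\gamma_s,\ h\diamond\Nn_\tau\le\Gamma_{t-s-\tau}).
\]
By Proposition \ref{prop:step}, $|A(s)-A(s+\tau)|\le C\tau^{1+\kappa}$. Summing over the $t/\tau$ steps and letting $\tau\to0$ shows that $A(0)=A(t)$. Using Lemma \ref{lem:reverse} once more, this reads
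\[
\E\,\W(h\ge\gamma_0,\ h\diamond\M_t\le\Gamma_0)=\E\,\W(h\ge\gamma_0,\ h\diamond\Nn_t\le\Gamma_0).
\]
As in \eqref{eq:zeta}, each side has the form $\E(\zeta_+-\zeta_-)^+$ with $\zeta_-=\sup(\gamma_0-B)$. Let $s_0\to0$. By Proposition \ref{prop:known}\ref{k:shape}, $\zeta_-\to\max_i[u_i-B(x_i)]$ in $L^1$. We conclude that
\begin{equation}\label{eq:orthant}
\int\prod_i\one\{h(x_i)\ge u_i\}\,\Pp(h\diamond\M_t\le\Gamma_0)\,\W(dh)=\int\prod_i\one\{h(x_i)\ge u_i\}\,\Pp(h\diamond\Nn_t\le\Gamma_0)\,\W(dh),
\end{equation}
and that both sides are finite.

The sets $\bigcap_i\{h(x_i)\ge u_i\}$ form a $\pi$-system that generates the Borel $\sigma$-algebra, and countably many of them cover the space. So the two probabilities in \eqref{eq:orthant} agree for $\W$-almost every $h$. Letting $(y_j,v_j)$ range over lists of rational points, we obtain
\begin{equation}\label{eq:ae}
h\diamond\M_t\eqd h\diamond\Nn_t\qquad\text{for $\W$-almost every }h.
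\end{equation}

\smallskip\noindent\textbf{Step 2: $\lambda>0$.}
If $\lambda=0$, then \eqref{eq:ae} gives $(B\diamond\M_1)(0)=B(\mu)+c$ almost surely. It follows that $\M_1(\mu+1,0)\le B(\mu)-B(\mu+1)+c$ almost surely. This is impossible, since the left-hand side is finite and the right-hand side is an independent nondegenerate Gaussian.

\smallskip\noindent\textbf{Step 3: general initial data.}
Let $f$ take finite values at finitely many points $x_i$, and equal $-\infty$ elsewhere. For large $n$, consider the functions $h$ with the following properties:
\begin{itemize}
\item $|h(x_i)-f(x_i)|\le1/n$, and $h\le f(x_i)+2/n$ on $[x_i-1/n,x_i+1/n]$, for each $i$;
\item $h\le-n$ on the rest of $[-n,n]$;
\item $h(x)\le|x|$ for $|x|\ge n$.
\end{itemize}
They form a set of positive $\W$-measure, so we may choose such a function $h_n$ satisfying \eqref{eq:ae}. By continuity and \ref{L3}, almost surely $h_n\diamond\M_t\to f\diamond\M_t$ pointwise, and likewise for $\Nn$. Hence $f\diamond\M_t\eqd f\diamond\Nn_t$. The same equality of finite-dimensional distributions holds for every continuous $f$, by restricting $f$ to finite sets that increase to $\mathbb Q$.

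\smallskip\noindent\textbf{Step 4: conclusion.}
Fix $(x,s)$. By \ref{L1} and \ref{L2}, the profiles $\M(x,s;\cdot,s+j2^{-n})$, $j\ge1$, form a Markov chain. By Step 3, its initial law and transition kernel are the same as for $\Nn$. Letting $n\to\infty$ and using continuity, we get $\M(x,s;\cdot,\cdot)\eqd\Nn(x,s;\cdot,\cdot)$.

The function
\[
\M\bigl(x-\mu s/\lambda,\,s/\lambda;\ y-\mu t/\lambda,\,t/\lambda\bigr)-c(t-s)/\lambda
\]
therefore satisfies the hypotheses of Proposition \ref{prop:known}\ref{k:DZ}. It is a directed landscape, which proves \eqref{eq:main}. \qed

\appendix
\section{Auxiliary results}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:N}]
Conditions \ref{L1} and \ref{L2} and Brownian invariance follow from Proposition \ref{prop:known}\ref{k:sym} and \ref{k:BM}. For $t\le1$ and $\chi<1/3$, Proposition \ref{prop:known}\ref{k:shape} gives
\[
\Bigl|\Nn_t(x,y)-ct+\frac{(x-y-\mu t)^2}{\lambda t}\Bigr|\le CKt^\chi(1+|y|+|x-y|).
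\]
Terms linear in $|x-y|$ can be absorbed into the parabola, and \ref{L3} follows.

For \ref{L4}, note that $t^{2\chi}/t^{2/3}$ is a negative power of $t$. By scaling, it suffices to show that the restrictions of $\Ll_1$ to $(-\infty,0]^2$ and $[d,\infty)^2$ have mixing coefficient $O(d^{-p})$ for every $p$. A sharp estimate of this type appears in \cite{HP}; the following short argument is enough here.

Rescaled exponential last passage percolation converges to $\Ll$ uniformly on compact sets \cite{DV1}. In the rescaled model, consider the geodesics from $(0,0)$ to $(0,1)$ and from $(d,0)$ to $(d,1)$. With probability at least $1-Ce^{-d^3/C}$, uniformly in the scaling parameter, neither moves farther than $d/3$ from its starting position \cite{BGZ}. On this event, the ordering of geodesics shows that passage times from time $0$ to time $1$ with both endpoints in $(-\infty,0]$ equal the passage times restricted to the left of $d/2$. The same holds on the right. The two restricted families are independent. This bounds the covariances of bounded continuous functions of finitely many values, and the bound passes to the limit. It extends to all events by approximation.

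Finally, $\E(B\diamond\Ll_t)(y)$ does not depend on $y$ and is additive in $t$, by Brownian invariance. It is also proportional to $t^{1/3}$, by scaling, so it vanishes. Proposition \ref{prop:known}\ref{k:sym} gives $\Ll_t(x,0)+2\theta x\eqd\Ll_t(x,\theta t)+\theta^2t$ as processes in $x$. Hence $\E(B_\theta\diamond\Ll_t)(y)=2\theta y+\theta^2t$, and the formula for $\Nn$ follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:reverse}]
The measure $\W$ is invariant under translations and height shifts, so it suffices to treat $\Nn=\Ll$. Write $h_t=B\diamond\Ll_t$.

Reversing time in the stationary TASEP of density $1/2$ reverses the direction of the jumps. Exchanging particles and holes, which negates the height function, reverses it again. The stationary TASEP converges to the KPZ fixed point started from $B$, jointly with its initial data \cite[Theorem 3.13]{MQR}. In the limit, this symmetry becomes
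\[
(B,\,h_t)\eqd\bigl(h_t(0)-h_t,\ h_t(0)-B\bigr).
\]
After adding a Lebesgue distributed constant, we see that $(h,\,h\diamond\Ll_t)$ and $(-(h\diamond\Ll_t),\,-h)$ have the same law under $\W\otimes\Pp$. The left-hand side of the lemma therefore equals
\[
\int\Pp\bigl(h(x)+\Ll_t(x,y)+\gamma(y)\le0\text{ for all }x,y\bigr)\,G(-h)\,\W(dh).
\]
Replace $h$ by $-h$, and use $\Ll_t(x,y)\eqd\Ll_t(y,x)$.
\end{proof}

\begin{lemma}\label{lem:gauss}
\leavevmode
\begin{enumerate}[label=(\roman*),ref=(\roman*),font=\normalfont]
\item\label{g:harris} If $F$ and $G$ are bounded measurable functionals, respectively nondecreasing and nonincreasing for the pointwise order, then $\E[F(B)G(B)]\le\E F(B)\,\E G(B)$.
\item\label{g:persist} For all $\beta\in\R$ and $w>0$, $\Pp(\sqrt2B(x)+\beta x\le2w\text{ for all }|x|\le1)\le Cw^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For \ref{g:harris}, condition on the values of $B$ on a finite grid containing $0$. The conditional expectations of $F$ and $G$ are monotone functions of the independent increments of $B$, read outward from $0$. Apply Harris's inequality, refine the grid, and use martingale convergence.

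For \ref{g:persist}, the probability equals $q(\beta)q(-\beta)$, where $q(\beta)=\Pp(\sqrt2B(x)+\beta x\le2w\text{ on }[0,1])$. The function $q$ is log-concave by Pr\'ekopa's theorem. So the product is at most $q(0)^2$, and $q(0)\le Cw$ by the reflection principle.
\end{proof}

\end{document}
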